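\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\forget}{\mathrm{for}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Geometric representations of the braid groups\\ in exponential genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

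\begin{document}
\maketitle

\noindent\textbf{Abstract:}
Castel classified the homomorphisms from the braid group $\B_n$ to the mapping class group $\PMod(\Sigma_{g,b})$ for $g\leqslant n/2$. We treat the range $g\leqslant C^n$, where $C$ is an arbitrary constant, $n$ is large and $b$ is unrestricted. In this range, an irreducible homomorphism either has cyclic image or is obtained by lifting braids through a branched covering of the sphere. A similar statement holds for the subgroups of $\B_n$ of index at most $C^n$.

\medskip
\noindent\textbf{Keywords:} braid group, mapping class group, rigidity, branched covering, Hurwitz action, canonical reduction system.

\medskip
\noindent\textbf{AMS Subject Classification:} Primary 57K20, 20F36. Secondary 57M12.

\tableofcontents

\section{Introduction}

Castel [Ca] proved that, for $n\geqslant 6$ and $g\leqslant n/2$, a homomorphism $\B_n\to\PMod(\Sigma_{g,b})$ is cyclic or is a transvection of a monodromy homomorphism. Chen and Mukherjea [ChMu] obtained the same conclusion for $n\geqslant 26$ and $g\leqslant 2\lfloor n/2\rfloor-3$. They observed that it fails in larger genus, because of the curves $y^d=\prod(x-z_i)$. They also stated the expectation, which they attribute to Mirzakhani, that injections between mapping class groups always come from constructions such as embeddings and coverings of surfaces. For irreducible homomorphisms from $\B_n$ to another braid group, $n\geqslant5$, rigidity was recently established by De Pool, Huxford, Minahan and Schillewaert [DHMS]. We show here that branched coverings account for all the non-cyclic irreducible representations whose genus is at most exponential in $n$, whatever the base of the exponential.

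\subsection{The main objects}

\head{The surface} $\Sigma=\Sigma_{g,b}$ is a closed connected oriented surface $\overline\Sigma$ of genus $g$ with $b$ points removed, where $2-2g-b<0$. Its mapping class group is $\Mod(\Sigma)$, and $\PMod(\Sigma)$ is the subgroup that fixes each puncture. These are the groups of [Ca], where the punctures are drawn as boundary circles.

\head{A representation} $\rho$ of a subgroup $\Gamma$ of $\B_n$ is a homomorphism $\Gamma\to\Mod(\Sigma)$. It is \emph{cyclic} if its image is cyclic. It is \emph{irreducible} if its image preserves no nonempty essential multicurve. We write $\tau_1,\dots,\tau_{n-1}$ for the standard generators of $\B_n$.

\head{A covering representation} is obtained as follows. Fix a set $\mathbf z$ of $n$ points of $\mathbb C$, so that braids define mapping classes of $(S^2,\mathbf z,\infty)$. Let $p:\overline\Sigma\to S^2$ be a branched covering, preserving or reversing the orientation. Assume that it is unbranched outside $\mathbf z\cup\{\infty\}$ and sends the punctures of $\Sigma$ into this set. We say that $\rho$ is \emph{induced by $p$} if, for each $\beta\in\Gamma$, the classes $\beta$ and $\rho(\beta)$ have representatives such that
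\[ p\circ\rho(\beta)=\beta\circ p . \]
The double covering gives the monodromy homomorphism, and the other cyclic coverings are studied in [GhMc]. More generally, each characteristic subgroup of finite index of $\pi_1(\mathbb C\smallsetminus\mathbf z)$ gives an example. For instance, the homology covering modulo $q$ has genus less than $nq^n$, so it falls within our range as soon as $C>q$.

\subsection{The main theorems}

\begin{main}[Irreducible representations of $\B_n$]\label{thm:main}
For every $C>1$ there is an integer $n_0$ with the following property. If $n\geqslant n_0$, $g\leqslant C^n$ and $b\geqslant0$, then every irreducible representation $\B_n\to\PMod(\Sigma_{g,b})$ is cyclic or is induced by a branched covering. The same holds with $\Mod(\Sigma_{g,b})$ as target, provided that each orbit of punctures has at most $C^n$ elements.
\end{main}

\begin{main}[Subgroups of exponential index]\label{thm:virtual}
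For every $C>1$ there is an integer $n_0$ with the following property. Let $n\geqslant n_0$, let $\Gamma$ be a subgroup of $\B_n$, and let $\rho:\Gamma\to\Mod(\Sigma_{g,b})$ be irreducible. Assume that:
\begin{itemize}
\item[(i)] the index of $\Gamma$, the genus $g$ and the size of each orbit of punctures are at most $C^n$;
\item[(ii)] the kernel of $\rho$ contains no $\B_n$-conjugate of $\tau_1^{-1}\tau_2$.
\end{itemize}
Then the restriction of $\rho$ to some subgroup of finite index is induced by a branched covering.
\end{main}

Hypothesis (ii) cannot be dropped. The stabilizer of three strands has index less than $n^3$ and maps onto a free group of rank two, so it has irreducible representations that send a Dehn twist to a pseudo-Anosov class.

Reducible representations can be studied piece by piece.

\begin{maincor}[Pieces of a reducible representation]\label{cor:pieces}
Fix $C>1$, let $n$ be large and let $g\leqslant C^n$. Let $\rho:\B_n\to\PMod(\Sigma_{g,b})$ be any representation, and let $Y$ be a component of the complement of the canonical reduction system of its image. Then either some conjugate of $\tau_1^{-1}\tau_2$ preserves $Y$ and induces the identity on it, or the action on $Y$ of some subgroup of finite index of $\B_n$ is induced by a branched covering.
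\end{maincor}

\head{What is not proved here.} We do not compute $n_0$, so our theorems do not replace [Ca] and [ChMu] for small $n$. We have also not been able to remove the bound on $g$. When $g$ is of the order of $n!$, there are non-cyclic irreducible representations with finite image. We do not know whether, in arbitrary genus, all the irreducible representations whose image is not virtually cyclic are induced by coverings.

\subsection{Outline and sources of the method}

Suppose that $\rho$ is induced by $p$. An additional strand $x$ then gives a marked point of $p^{-1}(x)$, which moves over $\Sigma$ when $x$ moves. Our plan is to construct this marked point without knowing $p$.

Sections \ref{sec:fans} to \ref{sec:extension} concern the braid group alone. We relate its actions on sets of exponential size to Hurwitz actions for racks of bounded size, and we give a presentation of the Hurwitz stabilizers. This yields a criterion for extending a homomorphism to six more strands. In Section \ref{sec:point}, canonical reduction systems provide the marked point as long as six strands are frozen, and the criterion releases these strands. In Section \ref{sec:covering} we repeat the construction with two marked points and recover $p$. The facts on mapping class groups that we need are gathered in the appendix.

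Canonical reduction systems were brought to this problem by Castel [Ca]. Lemma \ref{lem:long} adapts to braids the commutator argument of Bochert [Bo] for permutation groups. The elements of Lemma \ref{lem:swap} are twisted cablings, as in [CKM]. Section \ref{sec:colourings} is close in spirit to the homological stability theorems for Hurwitz spaces [EVW], [LaLe]. It borrows clusters with trivial monodromy from [EVW], arc complexes from [HaWa], a retraction trick from [Pu], and the mutual link argument of [BFMWZ], attributed there to Putman. The class of the diagonal was used by Chen [Ch] to study homomorphisms between surface braid groups.

\head{Convention.} In a statement about $k$ strands, a number is \emph{exponential} if it is at most $C^k$, and a finite set is \emph{long} if it has at least $\varepsilon k$ elements, for some constants $C,\varepsilon>0$. We always assume that $k$ is large. The constants in a conclusion, and the lower bound on $k$, depend only on the constants in the hypotheses.

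\section{Homogeneous fans}\label{sec:fans}

\head{Hypotheses.} In Sections \ref{sec:fans} to \ref{sec:extension}, $\DD$ is a disc with $k$ marked points and a base point $o\in\partial\DD$, and $\B_k$ is its mapping class group. Products are composed from right to left.

\subsection{Tethers and fans}

A \emph{tether} is an isotopy class of embedded arcs from $o$ to a marked point. A \emph{fan} is a set of tethers that meet only at $o$. Its tethers are ordered from left to right at $o$. A fan is \emph{complete} if it has $k$ tethers. Any fan can be completed by adding tethers on its left, or on its right.

Let $\B_F$ be the braid group of a regular neighbourhood of the fan $F$. It acts transitively on the fans of a given length in this neighbourhood. If $F<F'$ and $F\cup F'$ is complete, then the stabilizer $\B_k(F')$ of $F'$ is $\B_F$, and the tethers on the left of $F'$ are the tethers of a disc with $|F|$ marked points. The same holds with left and right exchanged.

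For a fan $e<f$, let $a(e,f)$ be the half twist along $e\cup f$ that sends $e$ to $f$. In any larger fan, it fixes the tethers on the left of $e$ and those on the right of $f$. We set
\[ e*f=a(e,f)\,f . \]
This is the tether $e$ moved across $f$. The \emph{Hurwitz moves} $(e,f)\mapsto(f,e*f)$ on adjacent tethers, together with their inverses, connect all the complete fans. If $F<f$, then $F*f$ is a fan on the right of $f$, and it has the same half twists as $F$.

For a fan $e_1<e_2<\cdots$ and for $i<j<l$, we write $a_{ij}=a(e_i,e_j)$ and
\[ u_{ijl}=u(e_i,e_j,e_l)=a_{ij}^{-1}a_{il}=a_{il}\,a_{jl}^{-1}. \]
Thus $u_{123}=\tau_1^{-2}\tau_2\tau_1$ is conjugate to $\tau_1^{-1}\tau_2$. The element $u_{ijl}$ sends $e_i$ to $e_l$ and fixes the tethers outside the interval $[e_i,e_l]$. Let $U_F$ be the group generated by the elements $u$ of all the triples of $F$.

Given a subgroup $H$ of $\B_k$, a fan $F$ is \emph{homogeneous} if $U_F\subset H$. If $H$ is the stabilizer of a point $\xi$ in some action, we say that $F$ is \emph{homogeneous at $\xi$}. The two expressions of $u_{ijl}$ give $u_{123}u_{134}=u_{124}$ and $u_{124}u_{234}=u_{134}$. Hence:
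\begin{equation}\label{eq:four}
\parbox{13cm}{\emph{A fan of length $4$ is homogeneous as soon as two of its triples are, unless these are the triples $123$ and $234$.}}
\end{equation}

\begin{lem}[Properties of homogeneous fans]\label{lem:union}\mbox{}
\begin{itemize}
\item[(i)] A fan is homogeneous if all its triples containing the first two tethers are. The same holds for the last two tethers.
\item[(ii)] If two homogeneous subfans of a fan share three tethers, their union is homogeneous.
\item[(iii)] If $|F|\geqslant4$, the tethers of $F$ lie in one orbit of $U_F$. If $|F|\geqslant 6$, then $U_F$ is perfect, and it is generated by the groups $U_J$, where $J$ runs through the intervals of length $6$ of $F$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Apply \eqref{eq:four} to the subfans $12jl$, and then to the subfans $1ijl$. The other case is symmetric.

(ii) We add tethers one at a time. So let $F$ and $\{p_1,p_2,p_3,f\}$ be homogeneous, with $p_1<p_2<p_3$ in $F$ and $f\notin F$. Say that $e,e'\in F$ are linked if they are equal or if $\{e,e',f\}$ is homogeneous. By \eqref{eq:four} this is an equivalence relation, and the $p_i$ are linked. It suffices to link each other $e\in F$ to some $p_i$. If some $p_i$ is not between $e$ and $f$, apply \eqref{eq:four} to $\{p_i,p_j,e,f\}$. If $e<p_1$ and $p_3<f$, then $u(e,p_1,p_2)\in H$ sends $(e,p_3,f)$ to $(p_2,p_3,f)$. If $f<p_1$ and $p_3<e$, then $u(p_2,p_3,e)\in H$ sends $(f,p_1,p_2)$ to $(f,p_1,e)$.

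(iii) For the first claim, use $u_{123}$, $u_{124}$ and $u_{234}$. Now let $r=|F|\geqslant6$. By (i), the elements $u_{12l}$ generate $U_F$. They are conjugate to one another, by the first claim applied to $e_3,\dots,e_r$. So $u_{14r}=u_{124}^{-1}u_{12r}$ is a commutator. Since $u_{234}$ conjugates $u_{12r}$ to $u_{14r}$, the group is perfect. The last claim is (ii), applied to the subgroup generated by the $U_J$.
\end{proof}

\begin{lem}[Moving tethers]\label{lem:swap}\mbox{}
\begin{itemize}
\item[(i)] A subfan of $F$ that avoids the last two tethers is sent to a final segment of $F$ by some element of $U_F$.
\item[(ii)] Let $E''<E'<E$ be three blocks of six tethers in a fan. There are $s\in U_{E'\cup E}$ and $s'\in U_{E''\cup E'}$ such that $sE'=E$, $s'E''=E'$ and $ss's=s'ss'$. Moreover $s=\lambda s_0$, where $\lambda\in\B_{E'}$ and $s_0$ is the cabled half twist that sends $E'$ to $E$.
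\end{itemize}
\end{lem}

\begin{proof}
(i) Move the tethers one at a time, starting from the right. Each one has to advance by at least two places, which an element $u_{ijl}$ achieves.

(ii) Item (i) provides $s$. The braid $\lambda=ss_0^{-1}$ lies in $\B_{E'\cup E}$ and fixes $E$, so it lies in $\B_{E'}$. Let $s'=\lambda's_0'$ be the same braid shifted by one block. Sliding $\lambda$ and $\lambda'$ along the cables, we get $ss's=\lambda\lambda'^2s_0s_0's_0$ and $s'ss'=\lambda'^2\lambda\, s_0's_0s_0'$. These are equal.
\end{proof}

\subsection{Homogeneous fans at a random point}

In this subsection, $F$ is a fan, $\Omega$ is a finite $\B_F$-set, and $\xi$ is a uniformly random point of $\Omega$.

\begin{lem}[Existence of long homogeneous fans]\label{lem:long}
For each $C>1$ there is $\delta>0$ with the following property. If $m=|F|$ is large and $|\Omega|\leqslant C^m$, then with probability at least $1/2$ some subfan of $F$ of length at least $\delta m$ is homogeneous at $\xi$.
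\end{lem}

\begin{proof}
Let $B^i$ be the braid group of $e_1,\dots,e_i$, and let $d_i(\xi)=|B^i\xi|/|B^{i-1}\xi|\geqslant1$. Define $d_i'$ likewise from the braid groups of $e_i,\dots,e_m$ and of $e_{i+1},\dots,e_m$. The product of the $d_i$ is at most $C^m$, and so is that of the $d'_i$. Hence there is $i\in[m/3,2m/3]$ such that $\log d_i$ and $\log d_i'$ have expectation at most $K=7\log C$. Set $L=e^{8K}$.

Say that two of the tethers $e_1,\dots,e_i$ are equivalent if the stabilizer of $\xi$ in $B^i$ sends one to the other. The stabilizer of $e_i$ in $B^i$ is $B^{i-1}$. So $e_j$ and $e_{j'}$ are equivalent if and only if $a_{ji}\xi$ and $a_{j'i}\xi$ have the same $B^{i-1}$-orbit, where $a_{ii}=1$.

Call $e_j$ rare if $d_i(a_{ji}\xi)>L$. By Markov's inequality this has probability at most $1/8$. The tethers that are not rare fill at most $L$ equivalence classes. So the expected number of tethers whose class has fewer than $i/(8L)$ elements is at most $i/4$.

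The probability that a given set of tethers lies in one class depends only on the size of the set, since $B^i$ is transitive on subfans of each length. So the factorial moments of the size of the class of $e_j$, and hence its law, do not depend on $j$. Therefore the class of $e_i$ has at least $i/(8L)$ elements with probability at least $3/4$. By the same argument on the right, with probability at least $3/4$ the point $\xi$ is fixed by a braid $h$ of $e_i,\dots,e_m$ that sends $e_i$ to some $e_l$ with $l>i$.

Assume that both events occur, and let $e_j$ be equivalent to $e_i$, with $j<i$. Then $a_{ji}\xi=\alpha\xi$ for some $\alpha\in B^{i-1}$. As $h$ fixes $e_j$ and commutes with $\alpha$,
\[ a_{jl}\xi=ha_{ji}h^{-1}\xi=h\alpha\xi=\alpha\xi=a_{ji}\xi . \]
So $u_{jil}$ fixes $\xi$. By Lemma \ref{lem:union}(i), the class of $e_i$ is homogeneous.
\end{proof}

From now on, a \emph{class} of a fan is a maximal homogeneous subfan of length at least $3$. By Lemma \ref{lem:union}(ii), two distinct classes share at most two tethers.

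\begin{lem}[Classes are evenly spread]\label{lem:even}
Fix $\eta>0$ and $r\geqslant3$. Let $F$ be the union of two disjoint subfans $A$ and $A'$ of length $m$. With probability $1-O(m^{-r})$, uniformly in $\Omega$, every class $c$ of $F$ at $\xi$ satisfies $\big||c\cap A|-|c\cap A'|\big|\leqslant\eta m$.
\end{lem}

\begin{proof}
Give the sign $+1$ to $A$ and $-1$ to $A'$. Expand $\sum_c(|c\cap A|-|c\cap A'|)^{2r}$ as a signed sum over the $2r$-tuples of tethers, each tuple being counted once for every class that contains it. The tuples with at most two distinct entries contribute $O(\sum_c|c|^2)=O(m^3)$.

Any other tuple is counted once if it is homogeneous, and not at all otherwise. The probability of this event depends only on the number of distinct entries. By inclusion and exclusion, the signed number of tuples with a given pattern of equalities is a bounded combination of products of power sums of the signs. The odd power sums vanish, so this number is $O(m^r)$. Thus the whole sum has expectation $O(m^r)$, and Markov's inequality applies.
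\end{proof}

\section{Stabilizers of colourings}\label{sec:colourings}

\subsection{Colourings}

A \emph{rack} is a set $X$ with an operation $*$ such that each map $y\mapsto y*t$ is an automorphism of $(X,*)$. A \emph{colouring} is a map $\varphi$ from the tethers to a finite rack $X$ such that $\varphi(e*f)=\varphi(e)*\varphi(f)$. Its values on one complete fan can be chosen freely and determine it: this is the Hurwitz action of $\B_k$ on $X^k$. We write $\Lambda$ for the stabilizer of $\varphi$ in $\B_k$. Its index is at most $|X|^k$.

The \emph{monodromy} of $\varphi$ is the action on $X$ of the fundamental group of the punctured disc in which the meridian of a tether $e$ acts by $y\mapsto y*\varphi(e)$. Let $G$ be its image. Suppose that we change a tether by a loop at $o$ that has winding number zero around the end of this tether. Then its colour changes by the monodromy of the loop, as one sees by induction on the number of Hurwitz moves. In particular, each marked point determines a $G$-orbit in $X$, called its \emph{type}.

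A \emph{$t$-fan} is a fan whose tethers all have colour $t$. A fan, or a family of disjoint discs, is \emph{good} if the monodromy group of its complement is still $G$. Subfans of good fans are good, and so is every proper subfan of a $t$-fan.

If $F$ is a $t$-fan, then $U_F\subset\Lambda$. Indeed, let $t_i$ be the image of $t$ under the $i$-th power of $y\mapsto y*t$. A Hurwitz move turns the colours $(t_i,t_j)$ into $(t_j,t_{i+1})$, and it follows that $\tau_1^{-2}\tau_2\tau_1$ preserves $(t,t,t)$.

\head{Hypotheses.} In the rest of this section, $t\in X$ has orbit $\Orb$, and the number of points of type $\Orb$ is large in terms of $|X|$.

\subsection{A simply connected complex}

Let $W_d$ be the semi-simplicial set whose $j$-simplices are the good $t$-fans of length $(j+1)d$, cut into $j+1$ consecutive blocks of length $d$. Faces are obtained by omitting blocks.

\begin{prop}\label{prop:connected}
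The complexes $W_1$ and $W_6$ are nonempty, connected and simply connected.
\end{prop}

We use two results from the literature.

\begin{itemize}
\item \emph{The disc complex} [SkWu]. On a connected orientable surface with $m$ marked points, the complex of disjoint discs each containing $d\geqslant2$ marked points is $(\lfloor\frac{m+1}{2d-1}\rfloor-2)$-connected.
\item \emph{The link argument} [HaVo, Section 2.1]. Let $V\subset V'$ be simplicial complexes. Call a nonempty simplex $v$ of $V'$ \emph{bad} if it is a union of minimal simplices not in $V$. Let $L_v$ consist of the simplices $v'$ in the link of $v$ such that $w\cup v'\in V$ for every face $w$ of $v$ that lies in $V$, the empty face included. If $L_v$ is $j$-connected for all bad $v$ of dimension at most $j+1$, then $V$ is $j$-connected if and only if $V'$ is.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:connected}]
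Set $N=6\,|X|!$. Picture a monochromatic fan of length $N$, with colour in $\Orb$, as running along a common \emph{stem} and then spreading out in a disc. We may replace the stem by any other one which forms with it a loop of winding number zero around the disc. The new fan is monochromatic, and its colour has changed by the monodromy of that loop. A \emph{cluster} is an equivalence class of fans for this operation. Clusters are disjoint if their discs are. The monodromy around a cluster is trivial, since $|G|$ divides $N$.

\step{Step 1. Families of clusters.} Fix $j$. Let $S$ be the complement in $\DD$ of a family of clusters, and assume that $S$ contains many points of type $\Orb$. We claim that the complex $V'(S)$ of disjoint clusters in $S$ is $j$-connected.

Enlarge $V'(S)$ by also allowing as vertices the discs that contain $N|X|$ points of type $\Orb$ and no other marked point. These discs span a disc complex. The bad simplices relative to it are the families of clusters, and $L_v$ is again a disc complex. So the enlarged complex is $j$-connected. By the pigeonhole principle each of these discs contains a cluster. Choosing one in each disc defines a retraction onto $V'(S)$, which proves the claim.

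\step{Step 2. Good families.} For a simplex $v$ of $V'(S)$, let $G_v$ be the monodromy group of its complement in $S$. A subcomplex $V$ is \emph{saturated} if the conditions $v\in V$, $v\subset v'$ and $|G_{v'}|=|G_v|$ imply $v'\in V$; here $v$ may be empty. We show by induction on $|G_\varnothing|$ that a saturated subcomplex is $j$-connected when $S$ has enough points of type $\Orb$.

If $v$ is bad, then $|G_v|<|G_\varnothing|$. By Step 1 and the link argument, it suffices to show that $L_v$ is saturated in $V'(S\smallsetminus v)$. Let $v'\in L_v$ and $v'\subset v''$, with $|G_{v\cup v''}|=|G_{v\cup v'}|$. Let $w\in V$ be a face of $v$. The groups $G_{w\cup v''}$ and $G_{w\cup v'}$ are both generated by $G_{v\cup v''}$ and by the monodromies of the discs of $v\smallsetminus w$, joined to the base point outside $v\cup v''$. So they are equal, and $w\cup v''\in V$, as required.

In particular, the complex of good families of clusters is simply connected, and so are the links of its simplices with at most four vertices. It follows that the poset $\mathcal P$ of good families of at least five clusters is simply connected. Indeed, if we add the smaller families to $\mathcal P$ by decreasing size, each one is attached along its link.

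\step{Step 3. Stems.} For $v\subset v'$ in $\mathcal P$, let $W(v,v')$ be the complex of systems of disjoint stems that avoid the discs of $v'$, lead to distinct clusters of $v$, and give them the colour $t$. We claim that it is simply connected.

Collapse the clusters of $v$ to points, and remove the other clusters of $v'$ and the other marked points. Since $v'$ is good, the monodromy on $\Orb$ defines a connected covering of the resulting surface. We are in the following situation: a connected surface has a connected covering, $r$ marked points and at least one base point on its boundary, and each of these points has a chosen lift. The complex consists of the systems of disjoint arcs from base points to distinct marked points that lift to arcs between chosen lifts. We show by induction that it is $j$-connected for $r\geqslant 2j+3$.

It is nonempty for $r\geqslant1$: a path with the required lift exists, and it can be made embedded by pushing its crossings off its end. Let $j\geqslant0$, and fix a vertex $e$, ending at $y$. The vertices ending at $y$ are pairwise non-adjacent, and their links are $(j-1)$-connected by induction. So a sphere of dimension at most $j$ can be pushed off these vertices.

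If some arc of the sphere crosses $e$, let $f$ be the arc whose crossing is nearest to $y$. Push this crossing across $y$ to get a vertex $f'$. The arcs $f$ and $f'$ bound a bigon containing $y$. The complex $L$ of the complement of this bigon has $r-2$ marked points, so it is $(j-1)$-connected. Every simplex of the sphere that contains $f$ lies in the cone over $L$ with apex $f$. The join of $L$ with $\{f,f'\}$ is $j$-connected, so replacing $f$ by $f'$ does not change the homotopy class of the sphere. After finitely many such steps, the sphere lies in the star of $e$.

\step{Step 4. Conclusion.} To a chain $v_0\subset\dots\subset v_j$ in $\mathcal P$ attach the complex $W(v_0,v_j)$, and let $\mathcal Z$ be the homotopy colimit of this diagram. It maps to $|\mathcal P|$ with simply connected fibres, so it is simply connected. Keeping the last $d$ tethers of each cluster defines a map $\mathcal Z\to W_d$.

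For a vertex or an edge $w$ of $W_d$, carry out the same construction in the disc of the tethers on the left of $w$. We get a nonempty connected space $\mathcal Z_w$ with a map to $\mathcal Z$, and its image in $W_d$ lies in the link of $w$. If $w$ is an edge, then $\mathcal Z_w$ also maps to the spaces of its two ends.

Every vertex of $W_d$ is thus adjacent to the image of $\mathcal Z$, so $W_d$ is connected. Given an edge loop $(w_i)$, pick a point in each $\mathcal Z_{w_iw_{i+1}}$, and join consecutive points in $\mathcal Z_{w_i}$. The loop is homotopic to the image of the resulting loop of $\mathcal Z$, so it is contractible.
\end{proof}

\begin{cor}[Generators and relations for $\Lambda$]\label{cor:presentation}\mbox{}
\begin{itemize}
\item[(i)] For $j\leqslant18$, good $t$-fans of length $j$ exist and form one orbit of $\Lambda$.
\item[(ii)] If $J$ is a good $t$-fan of length $4$ and $e\in J$, then $\Lambda$ is generated by $U_J$ and the stabilizer of $e$ in $\Lambda$.
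\item[(iii)] Let $E''<E'<E$ be a good $t$-fan made of three blocks of six, and let $s,s'$ be as in Lemma \ref{lem:swap}. Let $\Lambda_1$ and $\Lambda_2$ be the stabilizers in $\Lambda$ of $E$ and of $E'\cup E$. Then $\Lambda$ is the quotient of the free product of $\Lambda_1$ and $\langle s\rangle$ by the relations $[s,\Lambda_2]=1$ and $ss's=s'ss'$.
\end{itemize}
\end{cor}

\begin{proof}
(i) Apply Proposition \ref{prop:connected} on the left of a good $t$-fan of bounded length: the fan can be extended. So an edge of $W_1$ lies in a $t$-fan $J$ of length $4$, and $U_J\subset\Lambda$ sends one end of the edge to the other. As $W_1$ is connected, $\Lambda$ is transitive on its vertices. For longer fans, fix the last tether and use induction in the disc on its left.

(ii) The group $\Lambda$ is transitive on the vertices and on the edges of the connected complex $W_1$. So it is generated by the stabilizer of $e$ and by one element that sends $e$ to a neighbour. We can take this element in $U_J$.

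(iii) This is the presentation given by the action on the simply connected complex $W_6$, which has one orbit of simplices in each of the dimensions $0$, $1$, $2$; see [Br]. The edge $(E',E)$ gives the generator $s$ and the commutation relations. The other two edges of the triangle $(E'',E',E)$ are the images of $(E',E)$ by $s'^{-1}$ and $(s's)^{-1}$. So the triangle gives the relation that compares the two elements $ss'$ and $ss's$, which both send $E''$ to $E$. This is the braid relation.
\end{proof}

\section{From a finite action to a colouring}\label{sec:model}

\begin{prop}[A colouring that detects homogeneity]\label{prop:model}
Let $\B_k$ act on a set $\Omega$ of exponential size, let $\omega\in\Omega$, and let $I$ be a long set of marked points. There are a colouring by a rack of bounded size and an orbit $\Orb$ of its monodromy group such that:
\begin{itemize}
\item[(i)] the set of points of $I$ of type $\Orb$ is long;
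\item[(ii)] for each $t\in\Orb$, every good $t$-fan is homogeneous at every point of $\Lambda\omega$.
\end{itemize}
\end{prop}

\begin{proof}
We may replace $\omega$ by any point $\xi$ of its orbit under the stabilizer of $I$, and transport the colouring back. For two fans $T,T'$ of length at least $3$, write $T\sim T'$ if $T\cup T'$ is a fan that is homogeneous at $\xi$. By Lemma \ref{lem:union}(ii), this relation is transitive among the subfans of one fan. Moreover $T\sim T'$ is equivalent to $T*f\sim T'*f$ whenever $T\cup T'<f$.

\step{Step 1. Choice of $\xi$.} Take a fan $A_1<\dots<A_7$ ending in $I$, whose seven blocks have length $m=\lfloor|I|/7\rfloor$. Let $\delta$ be given by Lemma \ref{lem:long} for $A_1$. Set $q=\lceil3/\delta\rceil$ and $\eta=\delta/(6q+6)$.

For each subset $R$ of $A_1\cup A_2\cup A_3$ with at most $9q$ elements, fix a complete fan that begins with $R,A_4,\dots,A_7$. For each tether $f\notin R$ of this fan, two of the blocks $A_4,\dots,A_7$ lie entirely on the same side of $f$. Call them $A$ and $A'$, with $A'$ nearer to $f$. Moving $A'$ across $f$ gives a block $A'_f$, and we call $A\cup A'_f$ an \emph{auxiliary fan}.

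There are $O(k^{9q+1})$ auxiliary fans. Apply Lemma \ref{lem:long}, and Lemma \ref{lem:even} with $r=9q+2$, to a random $\xi$. We can choose $\xi$ so that $A_1$ contains a homogeneous subfan of length at least $\delta m$, and so that the conclusion of Lemma \ref{lem:even} holds for all the fans $A_i\cup A_j$ and all the auxiliary fans.

The \emph{weight} of a class $c$ of $A_1\cup\dots\cup A_7$ is $|c\cap A_1|$. At most $q$ classes have weight at least $\delta m/2$. So there is an interval $[w-3\eta m,w)$ in $[\delta m/2,\delta m)$ that contains no weight. Let $\Q$ be the nonempty set of classes of weight at least $w$. Choose pairwise disjoint triples $R^i_c\subset c\cap A_i$, for $c\in\Q$ and $i=1,2,3$, and let $R$ be their union. The tethers disjoint from $R$ and on its right are called \emph{free}.

\step{Step 2. Free tethers permute $\Q$.} Say that a free tether $f$ \emph{acts by} a permutation $\mu$ of $\Q$, written on the right, if
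\[ R^1_{c\mu}\sim R^2_c*f\qquad\text{for all }c\in\Q . \]
By transitivity, we get an equivalent condition if the upper indices $(1,2)$ are replaced by $(1,3)$ or by $(2,3)$. We claim that each free tether $f$ of the complete fan chosen for $R$ acts by some permutation.

Let $c\in\Q$. After it has been moved across $f$, the set $c\cap A'$ is still homogeneous, of length at least $w-\eta m$. So its class in the auxiliary fan has at least $w-2\eta m$ tethers in $A$. These lie in a class $c'$ of weight at least $w-3\eta m$, so $c'\in\Q$. The map $c\mapsto c'$ is injective, by transitivity. If $A<A'<f$, then
\[ R^1_{c'}\sim(c\cap A')*f\sim R^2_c*f , \]
so $f$ acts by $c\mapsto c'$. If $f<A'<A$, then $R^2_{c'}$ is related to the moved copy of $c\cap A'$. Moving both across $f$ gives $R^2_{c'}*f\sim c\cap A'\sim R^1_c$, so $f$ acts by the inverse permutation.

\step{Step 3. The colouring of the free tethers.} For a free tether $e$, let $\Q(e)$ be the set of $c\in\Q$ such that $R^1_c\cup\{e\}$ is homogeneous at $\xi$; we may equally use $R^2_c$. Let $f<f'$ be free tethers that act by $\mu$ and $\nu$, and set $f''=f*f'$. Then
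\[ R^1_{c\mu\nu}\sim R^2_{c\mu}*f'\sim(R^3_c*f)*f'=(R^3_c*f')*f''\sim R^2_{c\nu}*f'' . \]
The first three terms lie in one fan, and so do the first one and the last two. Hence $f''$ acts by $\nu^{-1}\mu\nu$. Conversely, the same chain shows that $f$ acts by $\mu$ if $f'$ acts by $\nu$ and $f''$ acts by $\nu^{-1}\mu\nu$. Next, $R^2_c\cup\{f\}$ is homogeneous if and only if $(R^2_c*f')\cup\{f''\}$ is, and this holds if and only if $R^1_{c\nu}\cup\{f''\}$ is. Hence $\Q(f'')=\Q(f)\nu$.

Let $X$ be the set of pairs formed by a permutation and a subset of $\Q$, with the rack operation $(\mu,D)*(\nu,D')=(\nu^{-1}\mu\nu,D\nu)$. Give each free tether $f$ of our complete fan the colour $(\mu,\Q(f))$, with $\mu$ as in Step 2. This defines a colouring $\varphi$ of the free tethers. By induction on Hurwitz moves, the second coordinate of $\varphi(e)$ is $\Q(e)$ for \emph{every} free tether $e$.

\step{Step 4. Extension to $R$.} For each $c\in\Q$, choose a long monochromatic subfan $F_c$ of $c\cap A_4$, of colour $t_c$. Extend $\varphi$ to $\DD$ by giving the colour $t_c$ to the three triples $R^i_c$. The monodromy group is unchanged.

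The stabilizer $\Lambda_R$ of $R$ in $\Lambda$ preserves the colours of the free tethers. So the following holds at every point of $\Lambda_R\xi$: a free fan of constant colour $(\mu,D)$ with $c\in D$ is homogeneous, and it remains so when the $R^i_c$ are added.

Apply Corollary \ref{cor:presentation}(ii) to the tethers of $R$ one after the other, starting from the left. We find that $\Lambda$ is generated by $\Lambda_R$ and by groups $U_J$, where $J$ consists of one tether of some $R^i_c$ and three tethers of $F_c$. These groups fix $\Lambda_R\xi$ pointwise. Hence $\Lambda\xi=\Lambda_R\xi$.

Let $\Orb$ be the orbit of one of the $t_c$. Then (i) holds. Each $t\in\Orb$ has a nonempty second coordinate. By Corollary \ref{cor:presentation}(i) there is a good $t$-fan made of three free tethers, and it is homogeneous at every point of $\Lambda\xi$. All the good $t$-fans of length $3$ are its images under $\Lambda$. This proves (ii).
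\end{proof}

\section{An extension criterion}\label{sec:extension}

\head{Hypotheses.} Here $F$ is a long fan whose last three blocks of six tethers are $E''<E'<E$, and $s,s'$ are as in Lemma \ref{lem:swap}. We are also given a group $\G$ with a homomorphism $\pr:\G\to\B_k$.

\begin{prop}[Releasing six strands]\label{prop:extension}
Let $H$ be a subgroup of exponential index of $\B_k(E)$ that contains $U_{F\smallsetminus E}$. Let $\ell:H\to\G$ be a homomorphic section of $\pr$, and let $\tilde s\in\pr^{-1}(s)$. Assume that $\tilde s$ commutes with $\ell(h)$ whenever $h\in H$ fixes $E'$, and that $\tilde s$ and $\ell(s')$ satisfy the braid relation.

Then $\pr$ has a homomorphic section $\hat\ell$ over a subgroup $\Lambda'$ of exponential index of $\B_k$, such that:
\begin{itemize}
\item[(i)] $s\in\Lambda'$ and $\hat\ell(s)=\tilde s$;
\item[(ii)] $\hat\ell=\ell$ on a subgroup $H_1$ of exponential index of $H$, and $H_1$ contains $U_{F_0\smallsetminus E}$ for some long final segment $F_0$ of $F$.
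\end{itemize}
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:model} to the disc on the left of $E$, with $\Omega=\B_k(E)/H$, with $\omega=H$, and with $I$ the set of ends of $F\smallsetminus E$. A long subfan of $F\smallsetminus E$, avoiding its last two tethers, has a constant colour $t\in\Orb$. By Lemma \ref{lem:swap}(i), an element of $U_{F\smallsetminus E}$ sends it to a final segment. This element fixes $\omega$, so we may transport the colouring by it. We extend the colouring to $\DD$ by giving the colour $t$ to $E$. Then a long final segment $F_0$ of $F$ is a $t$-fan.

Let $\Lambda\subset\B_k$ be the stabilizer of this colouring. Let $\Lambda_1\supset\Lambda_2\supset\Lambda_3$ be the stabilizers in $\Lambda$ of $E$, of $E'\cup E$ and of $E''\cup E'\cup E$. Set $H_i=H\cap\Lambda_i$. By Corollary \ref{cor:presentation}(ii), applied twelve times, $\Lambda_1$ is generated by $\Lambda_3$ and by groups $U_J$ with $J\subset F_0\smallsetminus E$ good. These groups fix $\Lambda_1\omega$ pointwise. So $\Lambda_1=\Lambda_3H_1$, and the three sets
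\[ T=\Lambda_1\times_{H_1}\G=\Lambda_2\times_{H_2}\G=\Lambda_3\times_{H_3}\G \]
are naturally identified. Here $[\lambda h,\gamma]=[\lambda,\ell(h)\gamma]$.

The group $\Lambda_1$ acts on $T$ on the left. Define $s[\lambda,\gamma]=[\lambda,\tilde s\gamma]$ for $\lambda\in\Lambda_2$. This is well defined because $\tilde s$ commutes with $\ell(H_2)$, and it commutes with the action of $\Lambda_2$. The element $s'\in H_1$ commutes with $\Lambda_3$, so $s'[\lambda,\gamma]=[\lambda,\ell(s')\gamma]$ for $\lambda\in\Lambda_3$. Hence $s$ and $s'$ satisfy the braid relation on $T$. By Corollary \ref{cor:presentation}(iii), we have defined an action of $\Lambda$ on $T$.

This action commutes with the right action of $\G$, which is free and has $|\Lambda_1\omega|$ orbits. Let $\Lambda'$ be the stabilizer of the $\G$-orbit of $[1,1]$, and define $\hat\ell$ by $\lambda[1,1]=[1,\hat\ell(\lambda)]$. The map $[\lambda,\gamma]\mapsto\lambda\,\pr(\gamma)$ from $T$ to $\B_k$ commutes with $\Lambda_1$ and with $s$, hence with $\Lambda$. So $\hat\ell$ is a section. Properties (i) and (ii) hold by construction.
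\end{proof}

\section{Marking a point on the surface}\label{sec:point}

\head{Hypotheses.} In Sections \ref{sec:point} and \ref{sec:covering}, $\Gamma$ and $\rho$ are as in Theorem \ref{thm:virtual}. The canonical reduction system $\sigma(\cdot)$, the \emph{pieces} and the \emph{active} pieces of a group are defined in the appendix. For a subgroup of $\Gamma$, these terms refer to its image under $\rho$.

\head{The additional strand.} Let $P=\mathbb C\smallsetminus\mathbf z$ and $x\in P$. Let $\A$ be the group of braids of $\mathbf z$ in $\mathbb C\smallsetminus\{x\}$. It is also the stabilizer of $x$ in the braid group of $\mathbf z\cup\{x\}$. So we have the two Birman sequences
\[ 1\to\pi_1(P,x)\to\A\xrightarrow{\ \forget\ }\B_n\to1,\qquad 1\to\pi\to\Mod(\Sigma,*)\to\Mod(\Sigma)\to1, \]
where $\pi=\pi_1(\Sigma,*)$. The group $\Mod(\Sigma,*)$ acts faithfully on $\pi$ and on the circle at infinity of $\tilde\Sigma$.

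Let $\DD$ be the complement in $S^2$ of a small disc around $x$, with the $k=n+1$ marked points $\mathbf z\cup\{\infty\}$. Then $\A$ is the stabilizer of $\infty$ in $\B_k$. We fix a fan ending at the $n$ points of $\mathbf z$, and we let $\DD_0$ be its regular neighbourhood. The map $\forget$ identifies the braid group of $\DD_0$ with $\B_n$. In this way $\B_n\subset\A\subset\B_k$.

\subsection{A subsurface attached to six strands}

We give $\Sigma$ a hyperbolic metric of finite area and represent curves by geodesics.

Cut the fan of $\DD_0$ into two halves. Their braid groups commute, so their intersections with $\Gamma$ have disjoint active pieces. Hence, for one half $A$, the group $\Gamma\cap\B_A$ has a piece $Y_0$ that is not active. By Lemma \ref{lem:size}, a subgroup $H_0$ of exponential index of $\B_A$ lies in $\Gamma$, preserves $Y_0$ and induces a cyclic group on it. Apply Lemma \ref{lem:long} to $\B_A/H_0$, and translate the resulting fan back to the coset $H_0$. We get a long fan $F$ in $\DD_0$ with $U_F\subset H_0$. As $U_F$ is perfect, it acts trivially on $Y_0$.

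Place the base point $*$ in $Y_0$. For $u\in U_F$, let $\tilde u\in\Mod(\Sigma,*)$ be the unique lift of $\rho(u)$ that fixes $\pi_1(Y_0,*)$ pointwise. The map $u\mapsto\tilde u$ is a homomorphism.

Let $J$ run through the intervals of length $6$ of $F$. By Lemma \ref{lem:perfect}, $Y_0$ lies in a piece $Z_J$ of $U_J$ on which $U_J$ acts trivially. By hypothesis (ii) of Theorem \ref{thm:virtual}, $Z_J\neq\Sigma$. Follow a generic path $\gamma$ from $*$ until it first meets the boundary of some $Z_J$. Call this interval $E$, and let $c$ be the curve that is met. The piece $Y$ of $U_E$ that lies beyond $c$ is active, by Lemma \ref{lem:perfect}.

A reflection of the sphere reverses the order of the fans and sends each element $u$ to the inverse of such an element. It affects neither the hypotheses nor the conclusions of our theorems. So we may assume that at least half of $F\smallsetminus E$ lies on the left of $E$. We discard the tethers on the right of $E$. Now $F$ is a long fan that ends with three blocks $E''<E'<E$, and we have the elements $s$ and $s'$ of Lemma \ref{lem:swap}.

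The path $\gamma$ embeds $\pi_1Y$ in $\pi$, and it determines lifts $\tilde c$ and $\tilde Y$ in $\tilde\Sigma$. We write $\tilde Y_0\subset\tilde Z_J$ for the lifts that contain the base point. Let $H$ be the group of the $h\in\forget^{-1}(\Gamma)$ that fix $E$ and such that $\rho(\forget\, h)$ acts trivially on $Y$. The stabilizer of $E$ commutes with $U_E$, so it permutes the active pieces of $U_E$ and induces a finite group on each of them. By Lemma \ref{lem:size}, $H$ has exponential index in $\B_k(E)$. For $h\in H$, let $\ell(h)$ be the lift of $\rho(\forget\, h)$ that fixes $\pi_1Y$ pointwise.

\begin{lem}[Compatibility of the two lifts]\label{lem:compatible}\mbox{}
\begin{itemize}
\item[(i)] If $u\in U_{F\smallsetminus E}$, then $u\in H$ and $\ell(u)=\tilde u$.
\item[(ii)] If $h\in H$ fixes $E'$, then $\ell(h)$ commutes with $\tilde s$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By Lemma \ref{lem:union}(iii), it suffices to show that $\tilde Y\subset\tilde Z_J$ for each interval $J$ of $F\smallsetminus E$. The multicurve $\sigma(U_J)$ is invariant under $U_E$, so it neither enters $Y$ nor crosses $c$. If it contained $c$, the piece of $U_J$ beyond $c$ would be active and would contain $Y$. This is impossible, since $U_J$ and $U_E$ commute. So $\gamma$ continues into $Y$ without leaving $Z_J$.

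(ii) Let $Y'$ be the active piece of $U_{E'\cup E}$ that contains $Y$, with its lift $\tilde Y'\supset\tilde Y$. Let $J$ be an interval of $E'\cup E$. The multicurves $\sigma(U_J)$ and $\sigma(U_{E'\cup E})$ are invariant under $U_J$, and they do not cross. Cut $\tilde\Sigma$ along the lifts of both. For $u\in U_J$, the element $\tilde u$ permutes the resulting regions and fixes the limit set of $\tilde Z_J$ pointwise. So it preserves each region that lies in $\tilde Z_J$ or is adjacent to it. The region that $\tilde\gamma$ enters on crossing $\tilde c$ is one of these, and it lies in $\tilde Y'$. Hence $\tilde u$ preserves $\tilde Y'$. Therefore $\tilde s$ preserves $\tilde Y'$.

The braid $h$ commutes with $U_{E'\cup E}$, so it induces an element of finite order on $Y'$. As it acts trivially on $Y$, it acts trivially on $Y'$, and $\ell(h)$ fixes $\pi_1Y'$ pointwise. The element $\tilde s\,\ell(h)\,\tilde s^{-1}$ also fixes $\pi_1Y'$ pointwise, and it lifts the same mapping class. So the two are equal.
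\end{proof}

\subsection{The marked point moves over the whole surface}

\begin{prop}\label{prop:point}
There are a subgroup $\Lambda'\subset\forget^{-1}(\Gamma)$ of exponential index and a lift $\hat\rho:\Lambda'\to\Mod(\Sigma,*)$ of $\rho\circ\forget$ such that:
\begin{itemize}
\item[(i)] for some long final segment $F_0$ of $F$, we have $U_{F_0}\subset\Lambda'$ and $\hat\rho(u)=\tilde u$ on $U_{F_0}$;
\item[(ii)] the restriction $\psi:\Lambda'\cap\pi_1P\to\pi$ of $\hat\rho$ has an image of finite index.
\end{itemize}
\end{prop}

\begin{proof}
Let $\G$ be the fibre product of $\forget^{-1}(\Gamma)$ and $\Mod(\Sigma,*)$ over $\Mod(\Sigma)$. By Lemma \ref{lem:compatible}, Proposition \ref{prop:extension} applies. It gives $\Lambda'$, $H_1$, $F_0$ and $\hat\rho$. The group generated by $U_{F_0\smallsetminus E}$ and $s$ contains $U_{E'\cup E}$, because $s's$ sends $E''\cup E'$ to $E'\cup E$. So this group is $U_{F_0}$, and (i) follows.

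\step{Step 1. A test element.} Let $\theta=s^2s's^{-2}$. With the notation of Lemma \ref{lem:swap}, we have $s^2=\lambda\lambda^+s_0^2$, where $\lambda^+\in\B_E$ commutes with $\lambda$, $s_0^2$ and $s'$. So $\lambda^+$ cancels in $\theta$, and $\theta$ is the identity on the disc in which $E$ spreads out. Sliding $x$ into this disc along the stem, we get $\theta'\in\A$ that fixes $E$ and satisfies $\forget\,\theta'=\theta$. Choose $j>0$ such that $\theta'^j\in H_1$. Then $w=\theta^j\theta'^{-j}$ lies in the domain of $\psi$, and
\begin{equation}\label{eq:test}
\tilde\theta^j=\psi(w)\,\ell(\theta'^j).
\end{equation}

\step{Step 2. We have $\psi(w)\neq1$.} Remove from the circle a limit point of $\tilde Y_0$ that is not a limit point of $\tilde Y$. The elements $\tilde u$ act by increasing homeomorphisms on the remaining line, so their periodic points are fixed. Assume that $\psi(w)=1$, and let $y$ be a limit point of $\tilde Y$. By \eqref{eq:test}, $\tilde\theta$ fixes $y$. So $\tilde s'$ fixes both $y$ and $\tilde s^{-2}y$.

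Suppose that $\tilde sy\neq y$. Then $\tilde s^{-1}y$ lies strictly between these two points, and hence so does $y_1=\tilde s'^{-1}\tilde s^{-1}y$. The braid relation gives
\[ \tilde s^{-1}y_1=\tilde s'^{-1}\tilde s^{-1}\tilde s'^{-1}y=y_1 . \]
But a fixed point of $\tilde s$ cannot separate $y$ from $\tilde s^{-2}y$. So $\tilde s$ fixes every limit point of $\tilde Y$, and $\rho(s)^{-1}Y=Y$. This is absurd, since $\rho(s)^{-1}Y$ is an active piece of $U_{E'}$, which commutes with $U_E$.

\step{Step 3. Finite index.} The group $\rho(\Gamma)$ is irreducible, and it is infinite because $Y$ is active. So it contains a pseudo-Anosov class. The image of $\psi$ is finitely generated and nontrivial, and it is normalized by a lift of a power of this class. Suppose that it has infinite index and is not a cyclic parabolic group. Then its convex core has a finite nonempty set of boundary geodesics, which this lift permutes. This is impossible for a pseudo-Anosov class.

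Finally, suppose that the image is cyclic parabolic. Then $\hat\rho(\Lambda')$ fixes its cusp, and acts on the complementary line by homeomorphisms that commute with the translation $\psi(w)$. Both $\tilde\theta^j$ and $\ell(\theta'^j)$ have fixed points on this line, so their translation numbers vanish. This contradicts \eqref{eq:test}.
\end{proof}

\section{Construction of the covering}\label{sec:covering}

Let $F_1$ be $F_0$ without its first two tethers. Let $\beta\in\Gamma$ be a braid that fixes $F_1$; the case $\beta=1$ is allowed. Choose a lift $\tilde\beta\in\Mod(\Sigma,*)$ of $\rho(\beta)$, and set
\[ \hat\rho_1(\lambda)=\tilde\beta\,\hat\rho(\beta^{-1}\lambda\beta)\,\tilde\beta^{-1}\qquad\text{for }\lambda\in\beta\Lambda'\beta^{-1}. \]
This is another lift of $\rho\circ\forget$. Its restriction to $\pi_1P$ is $\psi_1=\tilde\beta\circ\psi\circ\beta^{-1}$.

\subsection{Two marked points}

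We write $\Conf_2$ for the space of ordered pairs of distinct points.

\begin{lem}[The two points can be kept apart]\label{lem:two}
On a subgroup of finite index of $\pi_1\Conf_2(P)$, the homomorphism $\psi_1\times\psi$ to $\pi\times\pi$ lifts to $\pi_1\Conf_2(\Sigma)$.
\end{lem}

\begin{proof}
Take a point $x_1$ near $x$, outside $\DD_0$, and regard $\hat\rho_1$ as defined on braids of $\mathbf z\cup\{x_1\}$. Since $\beta$ commutes with $U_{F_1}$, the group $\hat\rho_1(U_{F_1})$ fixes $\tilde\beta(\pi_1Y_0)$ pointwise. So we can move the marked point of $\hat\rho_1$ to a point $*_1$ of $\rho(\beta)Y_0$, off the path $\gamma$, in such a way that $\hat\rho_1(U_{F_1})$ is represented by homeomorphisms equal to the identity on $\rho(\beta)Y_0$.

Now view $\hat\rho_1$ as a representation on $\Sigma^+=\Sigma\smallsetminus\{*_1\}$. For any subgroup of $U_{F_1}$, the point $*_1$ lies in a piece on which this subgroup acts trivially. So its canonical reduction system and its active pieces in $\Sigma^+$ are those it has in $\Sigma$. Therefore the construction of the lifts and the proof of Lemma \ref{lem:compatible} hold in $\Sigma^+$, with the fan $F_1$ and with the same $\gamma$ and $Y$.

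Let $\A^+\subset\B_{k+1}$ be the stabilizer of $x_1$ and of $\infty$. We obtain a lift $\tilde s^+\in\Mod(\Sigma,*_1,*)$, and a lift $\ell^+$ on a subgroup $H^+\subset\A^+$ of exponential index in $\B_{k+1}(E)$. Replace $H^+$ by the subgroup of its elements that fall in $H_1$ when $x_1$ is forgotten. It still has exponential index and contains $U_{F_1\smallsetminus E}$. Forgetting $*_1$ turns $\tilde s^+$ and $\ell^+$ into $\tilde s$ and $\ell$, that is, into $\hat\rho$.

Let $\G$ be the group of the pairs $(\lambda,\Phi)\in\A^+\times\Mod(\Sigma,*_1,*)$ with the following two properties: forgetting $x$ and $*$ gives a point of the graph of $\hat\rho_1$, and forgetting $x_1$ and $*_1$ gives a point of the graph of $\hat\rho$. By Proposition \ref{prop:extension}, the projection of $\G$ to $\A^+$ has a section over a subgroup of finite index. We restrict this section to the kernel $\pi_1\Conf_2(P)$ of $\A^+\to\B_n$.
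\end{proof}

\head{The maximal domain of $\psi$.} Consider the set $L$ of the $\alpha\in\pi_1P$ for which there is $\alpha'\in\pi$ such that $\psi(\alpha w\alpha^{-1})=\alpha'\psi(w)\alpha'^{-1}$ for all $w$ in some subgroup of finite index. Subgroups of finite index of $\pi$ have trivial centralizer, so $\alpha'$ is unique. Hence $L$ is a subgroup, and $\alpha\mapsto\alpha'$ is a homomorphism that extends $\psi$. We still call it $\psi$. Let $\hat P\to P$ be the finite covering defined by $L$, and let $\Psi:\hat P\to\Sigma$ be a map that induces $\psi$. Define $L_1=\beta(L)$, $\hat P_1$ and $\Psi_1$ in the same way from $\psi_1$.

\begin{lem}[Intersection forms]\label{lem:forms}\mbox{}
\begin{itemize}
\item[(i)] There are $\alpha\in\pi_1P$ and $\alpha'\in\pi$ such that $\alpha L_1\alpha^{-1}=L$ and $\psi(\alpha w\alpha^{-1})=\alpha'\psi_1(w)\alpha'^{-1}$ for all $w\in L_1$.
\item[(ii)] There is a rational number $c_0\neq0$ with the following property. Let $\Sigma'\to\Sigma$ be a finite Galois covering, and let $\Psi':P'\to\Sigma'$ be the pull-back of $\Psi$, where $P'$ may be disconnected. Then $\Psi'_*v\cdot\Psi'_*v'=c_0\,v\cdot v'$ for all $v,v'\in H_1(P';\mathbb Q)$.
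\end{itemize}
\end{lem}

\begin{proof}
Let $\mathcal L$ be the local system on $\Sigma\times\Sigma$ whose fibre at $(y,y')$ is the $\mathbb Q$-vector space spanned by the homotopy classes of paths from $y$ to $y'$. The constant paths form a section of $\mathcal L$ over the diagonal. Let $\Delta\in H^2(\Sigma\times\Sigma;\mathcal L)$ be its image under the Gysin map. This class vanishes on $\Conf_2(\Sigma)$.

Let $D$ be the fibre product $\hat P_1\times_P\hat P$, a closed submanifold of codimension $2$ of $\hat P_1\times\hat P$. Its complement is a finite covering of $\Conf_2(P)$. All these spaces are aspherical. So by Lemma \ref{lem:two}, on a further finite covering, $\Psi_1\times\Psi$ is homotopic to a map into $\Conf_2(\Sigma)$. By transfer, $(\Psi_1\times\Psi)^*\Delta$ vanishes on the complement of $D$. By the Gysin sequence, this class is the image of a flat section $\kappa$ over $D$ of the pull-back of $\mathcal L$.

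Let $\Sigma'\to\Sigma$ be a finite Galois covering. Over $(y,y')\in\Sigma'\times\Sigma'$, send a path to $1$ if its lift from $y$ ends at $y'$, and to $0$ otherwise. This morphism of local systems takes $\Delta$ to the class of the diagonal of $\Sigma'$, which computes the intersection form. If $\Sigma'$ has positive genus, this form is nonzero. The pull-backs of $\Psi_1$ and $\Psi$ are onto in rational $H_1$, by Proposition \ref{prop:point}. Hence $\kappa\neq0$.

On a component of $D$, the section $\kappa$ involves only finitely many paths. So each of them is invariant under a subgroup of finite index of the fundamental group of that component. The component corresponds to a double coset $L\alpha L_1$, and the path corresponds to an element $\alpha'$ of $\pi$. The invariance means that the identity of (i) holds on a subgroup of finite index. By maximality of $L$ and $L_1$, we get (i).

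For (ii), take $\beta=1$ and $\tilde\beta=1$. By definition of $L$, the section $\kappa$ is then supported on the diagonal of $\hat P\times\hat P$, where it is a multiple $c_0$ of the constant path. Hence $\Psi'\times\Psi'$ pulls back the class of the diagonal of $\Sigma'$ to $c_0$ times that of $P'$. We evaluate this equality on $v\times v'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:virtual}}

First, $\psi:L\to\pi$ is onto. Indeed, choose $\Sigma'$ of positive genus with $\pi_1\Sigma'\subset\psi(L)$. Then $P'$ has $[\pi:\psi(L)]$ components, and each of them maps onto $H_1(\Sigma')$. Classes carried by different components do not intersect. So by Lemma \ref{lem:forms}(ii) there is only one component.

It follows that, for every finite Galois covering $\Sigma'$, the surface $P'$ is connected and $\Psi'_*$ is onto. By Lemma \ref{lem:forms}(ii), the two intersection forms have the same rank:
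\begin{equation}\label{eq:genus}
\mathrm{genus}(P')=\mathrm{genus}(\Sigma').
\end{equation}

Each $\lambda\in\Lambda'\cap\B_n$ preserves $L$ and satisfies $\psi\circ\lambda=\hat\rho(\lambda)\circ\psi$. So the image under $\psi$ of a loop around a puncture of $\hat P$ has a conjugacy class that is fixed by a pseudo-Anosov class. This image is therefore trivial or peripheral. Let $P^\circ$ be obtained from $\hat P$ by filling in the punctures whose loops have trivial image. Then $\psi$ descends to a surjection $\pi_1P^\circ\to\pi$.

Since $\pi$ is residually finite, we can choose $\Sigma'$ so that the loops around the punctures of $\Sigma$ and of $P^\circ$ all have arbitrarily large order in the Galois group. Divide \eqref{eq:genus} by the degree and pass to the limit. The Riemann--Hurwitz formula gives $\chi(P^\circ)=\chi(\Sigma)$. The two surfaces also have the same genus, by \eqref{eq:genus} with $\Sigma'=\Sigma$. So they are homeomorphic.

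Surface groups are Hopfian, so $\pi_1P^\circ\to\pi$ is an isomorphism. It sends the loops around the punctures of $P^\circ$ to primitive peripheral elements, which belong to distinct punctures of $\Sigma$, and hence to all of them. By the Dehn--Nielsen--Baer theorem [FaMa], it is induced by a homeomorphism $P^\circ\to\Sigma$. Through this homeomorphism, the covering $\hat P\to P$ extends to a branched covering $p:\overline\Sigma\to S^2$, and the punctures of $\Sigma$ lie over $\mathbf z\cup\{\infty\}$.

A braid $\lambda\in\Lambda'\cap\B_n$ lifts to $\hat P$, since it preserves $L$. By the equality $\psi\circ\lambda=\hat\rho(\lambda)\circ\psi$, this lift permutes the filled punctures and induces $\rho(\lambda)$ on $\Sigma$. So the restriction of $\rho$ to $\Lambda'\cap\B_n$ is induced by $p$.\qed

\subsection{Proof of Theorem \ref{thm:main} and of Corollary \ref{cor:pieces}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
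The normal closure of $\tau_1^{-1}\tau_2$ is the commutator subgroup of $\B_n$. So a non-cyclic irreducible $\rho$ satisfies the hypotheses of Theorem \ref{thm:virtual}, with $\Gamma=\B_n$. Let $p$ be the covering constructed above. The braids $\beta$ such that $\rho(\beta)$ is represented by a lift of $\beta$ through $p$ form a subgroup $\Gamma_p$. It contains $U_{F_0}$, by Proposition \ref{prop:point}(i).

Let $\beta\in\B_n$ fix $F_1$. By Lemma \ref{lem:forms}(i), the automorphism $w\mapsto\alpha\beta(w)\alpha^{-1}$ preserves $L$, and
\[ \psi\big(\alpha\beta(w)\alpha^{-1}\big)=\alpha'\,\tilde\beta(\psi(w))\,\alpha'^{-1}\qquad\text{for all }w\in L . \]
This automorphism comes from a lift of $\beta$ to $\hat P$, and the lift induces $\rho(\beta)$ on $\Sigma$. So $\beta\in\Gamma_p$.

Complete $F_0$ on its left to a complete fan of $\DD_0$, and number the generators $\tau_i$ accordingly. Those up to and including the half twist of the first two tethers of $F_0$ fix $F_1$, so they lie in $\Gamma_p$. The following ones are obtained in turn from the elements $\tau_i^{-2}\tau_{i+1}\tau_i$ of $U_{F_0}$. Hence $\Gamma_p=\B_n$.
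\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pieces}]
By Lemma \ref{lem:size}, the stabilizer $\Gamma$ of $Y$ has exponential index, and its orbits on the punctures of $Y$ have exponential size. If $\Gamma$ induces an infinite group on $Y$, this group is irreducible and Theorem \ref{thm:virtual} gives the alternative. Otherwise the kernel of the action on $Y$ has exponential index, again by Lemma \ref{lem:size}. By Lemma \ref{lem:long}, this kernel contains a conjugate of $\tau_1^{-1}\tau_2$.
\end{proof}

\appendix
\section{Appendix: subgroups of the mapping class group}

We use the following form of the Nielsen--Thurston theory for subgroups; see [Iv]. Let $\M\subset\Mod(\Sigma)$. Its \emph{canonical reduction system} $\sigma(\M)$ is the set of essential curves that have a finite $\M$-orbit and cross no curve with a finite $\M$-orbit. It is a multicurve, and the components of its complement are the \emph{pieces} of $\M$. The group induced on a piece by its stabilizer is finite or irreducible. An infinite irreducible group contains a pseudo-Anosov class. It is either virtually cyclic, or it contains two independent pseudo-Anosov classes and has a finite centralizer. In this last case we call the piece \emph{active}. It follows that:
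\begin{itemize}
\item a curve with a finite $\M$-orbit does not enter an active piece of $\M$;
\item if $\M\subset\M'$, each active piece of $\M$ lies in an active piece of $\M'$;
\item if $\M'$ commutes with $\M$, then $\M'$ permutes the active pieces of $\M$ and induces a finite group on each of them, and the active pieces of $\M$ and of $\M'$ are disjoint.
\end{itemize}
Our subsurfaces are connected, essential and of negative Euler characteristic. A mapping class \emph{acts trivially} on a subsurface if it preserves it and induces the identity mapping class on it. An element of finite order that acts trivially on a subsurface is the identity.

\begin{lem}[Perfect groups]\label{lem:perfect}
Let $\M$ be a perfect group that acts trivially on a subsurface $Y_0$. Then $Y_0$ lies in a piece $Z$ on which $\M$ acts trivially, and beyond each boundary curve of $Z$ lies an active piece.
\end{lem}

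\begin{proof}
The curves in $Y_0$ and in its boundary are fixed, so $\sigma(\M)$ does not enter $Y_0$. Let $Z$ be the piece that contains $Y_0$. If $Z\neq Y_0$, then $Z$ contains a fixed essential curve. So the group induced on $Z$ is finite, and hence trivial.

Let $c$ be a boundary curve of $Z$, and let $Z'$ be the piece beyond it. The group $\M$ preserves $Z'$ and fixes its puncture at $c$. Suppose that $Z'$ is not active. The group induced on $Z'$ is then virtually cyclic and perfect, hence finite. As it fixes a puncture, it is cyclic, hence trivial. So $\M$ acts on $Z\cup c\cup Z'$ by powers of the twist along $c$, and this action is trivial since $\M$ is perfect. Thus $\M$ fixes a curve that crosses $c$, which contradicts $c\in\sigma(\M)$.
\end{proof}

\begin{lem}[Sizes of orbits]\label{lem:size}
Let $\M\subset\Mod(\Sigma_{g,b})$ preserve a multicurve. Let $M\geqslant g+1$ bound the sizes of the orbits of punctures. Then an orbit of curves of the multicurve has at most $6M$ elements, and an orbit of complementary components has at most $12M$ elements. A finite subgroup of the group induced on such a component has order at most $(12M)^3$. If the induced group is virtually cyclic, it has a cyclic subgroup of index at most $2(12M)^3$.
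\end{lem}

\begin{proof}
Consider an orbit of curves. Suppose first that they bound discs in $\overline\Sigma$. In genus $0$ we choose the disc with fewer punctures; if the two sides have the same number, the orbit has one element. These discs contain equally many punctures, so they are not nested, and they are disjoint. They all meet one orbit of punctures, so there are at most $M$ of them.

Suppose next that the curves are essential in $\overline\Sigma$. If $g\geqslant2$, they fall into at most $3g-3$ isotopy classes of $\overline\Sigma$. Each class is linearly ordered up to reversal, so it contains at most two curves of the orbit. If $g=1$, the annuli between consecutive curves contain punctures and form at most two orbits. So there are at most $2M$ curves.

This gives the first two bounds. It also shows that the orbits of punctures of a component have at most $12M$ elements. For a finite group acting on a component, use the Hurwitz bound if the component has genus at least $2$. In genus $1$, the stabilizer of a puncture has order at most $6$. In genus $0$, the stabilizer of three punctures is trivial. Finally, an infinite virtually cyclic group maps onto $\mathbb Z$ or onto the infinite dihedral group with finite kernel, which gives the last claim.
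\end{proof}

\section*{References}

\begin{description}
\item[{[BFMWZ]}] K.-U. Bux, M. Fluch, M. Marschler, S. Witzel, M. Zaremsky, \emph{The braided Thompson's groups are of type $F_\infty$}, J. Reine Angew. Math. \textbf{718} (2016), 59--101.
\item[{[Bo]}] A. Bochert, \emph{\"Uber die Zahl der verschiedenen Werthe, die eine Function gegebener Buchstaben durch Vertauschung derselben erlangen kann}, Math. Ann. \textbf{33} (1889), 584--590.
\item[{[Br]}] K. S. Brown, \emph{Presentations for groups acting on simply-connected complexes}, J. Pure Appl. Algebra \textbf{32} (1984), 1--10.
\item[{[Ca]}] F. Castel, \emph{Geometric representations of the braid groups}, Ast\'erisque \textbf{378} (2016); arXiv:1104.3698.
\item[{[Ch]}] L. Chen, \emph{Surjective homomorphisms between surface braid groups}, Israel J. Math. \textbf{232} (2019).
\item[{[ChMu]}] L. Chen, A. Mukherjea, \emph{From braid groups to mapping class groups}, arXiv:2011.13020.
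\item[{[CKM]}] L. Chen, K. Kordek, D. Margalit, \emph{Homomorphisms between braid groups}, arXiv:1910.00712.
\item[{[DHMS]}] R. De Pool, P. Huxford, D. Minahan, J. Schillewaert, \emph{Rigidity of maps between configuration spaces}, arXiv:2607.05826.
\item[{[EVW]}] J. Ellenberg, A. Venkatesh, C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. \textbf{183} (2016), 729--786.
\item[{[FaMa]}] B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.
\item[{[GhMc]}] T. Ghaswala, A. McLeay, \emph{Mapping class groups of covers with boundary and braid group embeddings}, arXiv:1804.10609.
\item[{[HaVo]}] A. Hatcher, K. Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. \textbf{17} (2017); arXiv:1508.04334.
\item[{[HaWa]}] A. Hatcher, N. Wahl, \emph{Stabilization for mapping class groups of 3-manifolds}, Duke Math. J. \textbf{155} (2010), 205--269.
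\item[{[Iv]}] N. V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Translations of Mathematical Monographs \textbf{115}, American Mathematical Society, 1992.
\item[{[LaLe]}] A. Landesman, I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.
\item[{[Pu]}] A. Putman, \emph{Partial Torelli groups and homological stability}, arXiv:1901.06624.
\item[{[SkWu]}] R. Skipper, X. Wu, \emph{Finiteness properties for relatives of braided Higman--Thompson groups}, arXiv:2103.14589.
\end{description}

\end{document}
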